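# Two-variable and anticyclotomic main conjectures for $p$-ordinary modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a newform of even weight on $\Gamma_0(N)$, ordinary at a prime $p\ge5$ not dividing $N$, whose residual representation is absolutely irreducible over $\mathbb Q(\mu_p)$. We prove the two-variable Iwasawa main conjecture for $f$, integrally, over every imaginary quadratic field of discriminant prime to $N$ in which $p$ splits. No big image, ramification or root number hypothesis is imposed. Under the Heegner hypothesis we deduce the Greenberg and Bertolini–Darmon–Prasanna main conjectures and, for $p\nmid(k-1)!\varphi(N)$ with $k$ the weight, the Heegner cycle main conjecture. The lower bound for Selmer groups comes from recent work of Xu. The new input is the upper bound, obtained by deforming the Selmer complex in many tame directions at once.

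## 1. Introduction

Fix a prime $p\ge5$ and a $p$-ordinary newform $f\in S_k(\Gamma_0(N))$, with $k=2r\geq 2$ and $p\nmid N$. Let $\mathcal O$ be the ring of integers of a sufficiently large extension of $\mathbb Q_p$, with uniformizer $\varpi$. We write $T=T_f(r)$ for the self-dual twist of Kato's lattice, $V=T[1/p]$ and $\overline T=T/\varpi T$. Let $K$ be an imaginary quadratic field of discriminant $-D_K$ such that
$$(D_K,N)=1,\qquad p\mathcal O_K=\mathfrak p\bar{\mathfrak p}. \tag{spl}$$
We denote by

- $K_\infty$, $K_\infty^{\rm cyc}$, $K_\infty^{\rm ac}$ the $\mathbb Z_p^2$-extension of $K$ and its cyclotomic and anticyclotomic subextensions;
- $\Lambda_K$, $\Lambda$, $\Lambda_{\rm ac}$ their Iwasawa algebras over $\mathcal O$;
- $(-)^{\rm ur}$ the extension of scalars to the completed maximal unramified extension of $\mathcal O$.

The algebraic objects are the dual ordinary and Greenberg Selmer groups $X_{\rm ord}$ and $X_{\rm Gr}$ (§2.2). The analytic objects are the two-variable $p$-adic $L$-functions $\mathcal L_p^{\rm PR}(f/K)$ and $\mathcal L_p^{\rm Gr}(f/K)$, and the anticyclotomic function $\mathcal L_p^{\rm BDP}(f/K)$, all as in [Xu26a]. We consider the hypotheses
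$$\overline T|_{G_{\mathbb Q(\mu_p)}}\text{ is absolutely irreducible}, \tag{irr}$$
$$D_K\text{ is odd},\quad D_K\ne3,\quad\text{and every }\ell\mid N\text{ splits in }K. \tag{Heeg}$$
Condition (irr) follows from absolute irreducibility over $\mathbb Q$ unless $k\equiv\frac{p+1}2\pmod{p-1}$; see [Xu26b, §1.3].

**Theorem A.** *Assume* (irr) *and* (spl).

1. *The module $X_{\rm ord}(f/K_\infty)$ is torsion, and*
$$\operatorname{char}X_{\rm ord}(f/K_\infty)=(\mathcal L_p^{\rm PR}(f/K))\quad\text{in }\Lambda_K.$$
2. *If* (Heeg) *holds, then $X_{\rm Gr}(f/K_\infty)$ is torsion, and its characteristic ideal in $\Lambda_K^{\rm ur}$ is $(\mathcal L_p^{\rm Gr}(f/K))$.*

**Theorem B.** *Assume* (irr), (spl) *and* (Heeg).

1. *The module $X_{\rm Gr}(f/K_\infty^{\rm ac})$ is torsion, and its characteristic ideal in $\Lambda_{\rm ac}^{\rm ur}$ is $(\mathcal L_p^{\rm BDP}(f/K))$.*

*Suppose also that $p\nmid(k-1)!\,\varphi(N)$. Let $\mathcal S$ be the compact ordinary Selmer group over $K_\infty^{\rm ac}$. Let $\kappa$ be the $\Lambda_{\rm ac}$-adic Heegner class of* [CH18], *scaled by a power of $\varpi$ to lie in $\mathcal S\setminus\varpi\mathcal S$.*

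2. *Both $\mathcal S$ and $X_{\rm ord}(f/K_\infty^{\rm ac})$ have rank one, and*
$$\operatorname{char}\bigl(X_{\rm ord}(f/K_\infty^{\rm ac})_{\rm tors}\bigr)=\operatorname{char}(\mathcal S/\Lambda_{\rm ac}\kappa)^2\quad\text{in }\Lambda_{\rm ac}.$$
3. *If $\dim H^1_f(K,V)=1$, then the Heegner class obtained from $\kappa$ at the trivial character is nonzero.*

Skinner and Urban [SU14] proved Theorem A(1) for $k\equiv2\pmod{p-1}$, under big image and ramification hypotheses and for suitable $K$. Elliptic curves are treated in [BSTW] and [BCS]. The Heegner point main conjecture is due to Perrin-Riou, and its Euler system divisibility to Howard [How04]. In higher weight, results under big image and further hypotheses are in [LV19] and [LPV26].

Our starting point is [Xu26a]. That paper formulates both conjectures in Theorem A, and proves one divisibility for their product with a quadratic twist. Its introduction leaves the Heegner cycle main conjecture open, for lack of the opposite divisibility. We prove the opposite divisibility in two variables.

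**Theorem C.** *If $\overline T$ is absolutely irreducible and* (spl) *holds, then $X_{\rm ord}(f/K_\infty)$ is torsion and its characteristic ideal contains $\mathcal L_p^{\rm PR}(f/K)$.*

The proof has two steps.

1. The zeta element lies in the kernel of an $a\times(a+1)$ matrix which presents a Selmer complex. We must show that it is a multiple of the vector of maximal minors. This would be automatic if the minors were coprime.
2. Beilinson–Flach classes of tame conductor deform the matrix and the zeta element together over $\Lambda_K[[u_1,\dots,u_d]]$. We choose the conductors so that the deformed minors are coprime near a given divisor.

Patching tame extensions, and computing their Bockstein maps by commutators, are ideas of [Ope26] and of Fan and Wan. They are developed in [Xu26b] for the prime $(\varpi)$ of the cyclotomic Iwasawa algebra and residually irreducible representations. Here the representation over $\mathbb Q$ is residually reducible, there is a local condition at $p$, and all divisors of $\Lambda_K$ must be treated. On the anticyclotomic line only symmetric Bockstein matrices occur, and we show that these suffice.

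We close with two remarks on the scope of the results.

(1) The zeta element, its reciprocity laws and the Eisenstein divisibility are quoted from the preprint [Xu26a], in the form of Theorem 2.3 below. We do not use the results of [Xu26b] or [Ope26] in the proofs.

(2) We do not prove the vanishing of cyclotomic $\mu$-invariants. Nor does Theorem B(3) give $L'(f/K,r)\ne0$ when $k>2$, since that would require the nondegeneracy of the archimedean height.

## 2. Setup

Until the end of Section 4 we assume (spl) and that $\overline T$ is absolutely irreducible.

### 2.1. Iwasawa algebras

Put $A=\Lambda_K$ and $\Gamma_K=\operatorname{Gal}(K_\infty/K)$, and let $\Psi:G_K\to\Gamma_K$ be the projection. Choose generators $\gamma_\pm$ of the two eigenspaces of complex conjugation on $\Gamma_K$. Then $I_{\rm ac}=(\gamma_--1)$ and $I_{\rm cyc}=(\gamma_+-1)$ are the kernels of $A\to\Lambda$ and $A\to\Lambda_{\rm ac}$.

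Let $S$ be the set of primes dividing $pND_K$, and $G_S$ the Galois group of the maximal extension of $\mathbb Q$ unramified outside $S\cup\{\infty\}$. Put
$$E=\mathbb Q(\mu_{p^\infty},\,v^{1/p^\infty}:v\in S).$$

**Lemma 2.1.** *The representation $\overline T|_{G_K}$ is absolutely irreducible. There is an element $g_0\in G_K$ which acts trivially on $T$ and on $E$, and satisfies $\Psi(g_0)=\gamma_-$.*

*Proof.* Let $E'$ be the compositum of $E$ and the field cut out by $T$. A prime dividing $D_K$ has pro-$p$ inertia group in $E'/\mathbb Q$, so $K\not\subset E'$. This gives the first claim, and
$$\operatorname{Gal}(KE'/\mathbb Q)=\operatorname{Gal}(K/\mathbb Q)\times\operatorname{Gal}(E'/\mathbb Q).$$
Every abelian extension of $K$ inside $KE'$ is therefore abelian over $\mathbb Q$. Hence $K_\infty\cap KE'=K_\infty^{\rm cyc}$, which gives $g_0$. ∎

### 2.2. Selmer complexes

Put $\mathbf T=T\otimes A(\Psi^{-1})$ and $\mathbf M=\operatorname{Ind}_K^{\mathbb Q}\mathbf T$. Locally above $p$, set $\mathbf T^{\rm rel}=\mathbf T$, $\mathbf T^{\rm ord}=\operatorname{Fil}^+\mathbf T$ and $\mathbf T^{\rm str}=0$. A pair $(\bullet,\circ)$ of these symbols defines a $G_{\mathbb Q_p}$-submodule
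$$\mathbf M^+=\mathbf T^\bullet|_{\mathfrak p}\oplus\mathbf T^\circ|_{\bar{\mathfrak p}}\subset\mathbf M.$$
Using continuous cochains, put $U_p=C(\mathbb Q_p,\mathbf M^+)$, and $U_v=C(G_{\mathbb Q_v}/I_v,\mathbf M^{I_v})$ for $v\ne p$. The Selmer complex [Nek06] is
$$C_{\bullet,\circ}=\operatorname{Cone}\Bigl(C(G_S,\mathbf M)\oplus\bigoplus_{v\in S}U_v\to\bigoplus_{v\in S}C(\mathbb Q_v,\mathbf M)\Bigr)[-1].$$
It gives an exact sequence
$$\bigoplus_vH^1(U_v)\to H^2_c(G_S,\mathbf M)\to H^2(C_{\bullet,\circ})\to H^2(U_p). \tag{2.1}$$
By Poitou–Tate duality and Shapiro's lemma, the cokernel of the first map is the dual Selmer group $X_{\bullet,\circ}$ of [Xu26a, §2.2]. We put $X_{\rm ord}=X_{\rm ord,ord}$ and $X_{\rm Gr}=X_{\rm rel,str}$. The same definitions apply over $\Lambda_{\rm ac}$.

**Lemma 2.2.**

1. *The complexes $C_{\rm ord,ord}$ and $C_{\rm rel,str}$ are represented, in degrees $1$ and $2$, by square matrices over $A$. The complex $C_{\rm rel,ord}$ is represented by a map $B:A^{a+1}\to A^a$.*
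2. *The group $H^1(C_{\bullet,\circ})$ is the subgroup of $H^1(G_S,\mathbf M)$ of classes which vanish in $H^1(\mathbb Q_p,\mathbf M/\mathbf M^+)$.*
3. *The inclusion $X_{\bullet,\circ}\subset H^2(C_{\bullet,\circ})$ has pseudo-null cokernel.*

*Proof.* For $v\neq p$, the module $\mathbf M^{I_v}$ is a free direct summand of $\mathbf M$. So the complexes are perfect, and their base changes are the Selmer complexes with the base-changed local conditions. The residual representation of $\mathbf M$ is the sum of $\overline T$ and its twist by $K$. Neither it nor its Tate dual has invariants, so the residual Selmer complex has cohomology only in degrees $1$ and $2$. The Euler characteristic is $2-\operatorname{rank}\mathbf M^+$. This proves (1).

All decomposition groups of finite places in $\Gamma_K$ are infinite. Hence $H^0(\mathbb Q_v,\mathbf M)=0$ for $v\in S$, and $H^1(U_v)=H^1(\mathbb Q_v,\mathbf M)$ for $v\ne p$ [Rub00, Appendix B.3]. This proves (2).

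The decomposition groups above $p$ are open in $\Gamma_K$. So $H^2(U_p)$ is finitely generated over $\mathcal O$, and (3) follows from (2.1). ∎

Let $\Theta_{\rm ord}(f/K)$ and $\Theta_{\rm Gr}(f/K)$ be the determinants of the two square matrices. When nonzero, they generate the characteristic ideals of $X_{\rm ord}$ and $X_{\rm Gr}$.

In the same way, the ordinary Selmer complex of $T\otimes\Lambda$ over $\mathbb Q$ has a determinant $\Theta(f)\in\Lambda$. Up to a unit it is unchanged when $S$ is enlarged. It is nonzero because the cyclotomic ordinary Selmer group is cotorsion [Kat04, Theorem 17.4(1)]. Writing $f^K$ for the quadratic twist, base change gives
$$(\Theta_{\rm ord}(f/K)\bmod I_{\rm ac})=(\Theta(f)\Theta(f^K))\ne0. \tag{2.2}$$
In particular $X_{\rm ord}(f/K_\infty)$ is torsion.

### 2.3. The zeta element

The paper [Xu26a] uses $T_f(k-1)$ on the branch $\omega^{1-r}$. A cyclotomic twisting automorphism of $A$, which preserves $I_{\rm ac}$, identifies its coefficient module with $\mathbf T$. We state its results in this self-dual normalization. Here $\mathcal L_p(f)\in\Lambda$ is the cyclotomic $p$-adic $L$-function.

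**Theorem 2.3** ([Xu26a]).

1. *There are a class $\mathcal Z\in H^1(C_{\rm rel,ord})$ and an injection $\operatorname{Col}:H^1(K_{\mathfrak p},\operatorname{Fil}^-\mathbf T)\to A$ with pseudo-null cokernel, such that $\operatorname{Col}(\operatorname{loc}_{\mathfrak p}\mathcal Z)=\mathcal L_p^{\rm PR}(f/K)$.*
2. *We have $(\mathcal L_p^{\rm PR}(f/K)\bmod I_{\rm ac})=(\mathcal L_p(f)\mathcal L_p(f^K))\ne0$.*
3. *Assume* (Heeg). *Then the conclusion of Theorem A(1) implies that of Theorem A(2). Moreover $(\mathcal L_p^{\rm Gr}(f/K)\bmod I_{\rm cyc})=(\mathcal L_p^{\rm BDP}(f/K))$, and this ideal is not divisible by $\varpi$.*
4. *Assume* (Heeg). *Let $F$ be a real quadratic field of odd discriminant $D_F\neq5$ such that:*
   - *$p$ is inert in $F$, and the primes dividing $D_F$ split in $K$;*
   - *each $\ell\mid N$ is inert in $F$ if $\ell\equiv-1\pmod p$, and split otherwise;*
   - *$\overline T$ is absolutely irreducible over $FK$ and over $F(\mu_p)$.*

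   *Then $\mathcal L_p^{\rm PR}(f/K)\mathcal L_p^{\rm PR}(f^F/K)$ divides $\Theta_{\rm ord}(f/K)\Theta_{\rm ord}(f^F/K)$ in $A$.*

In [Xu26a], part (1) is Definition 4.1 and Proposition 4.5. Part (2) is Theorem 4.3(1) and Corollary 3.5. Part (3) is Theorems 4.12, 4.3(2) and 3.13, the last of which is due to Hsieh. Part (4) is Theorem 5.5, which rests on Wan's work on Hilbert modular forms.

## 3. Beilinson–Flach elements and tame deformations

In Sections 3 and 4 we write $C=C_{\rm rel,ord}$. Thus $\mathbf M^+$ has rank three.

### 3.1. Classes of tame conductor

**Proposition 3.1.** *There are an integer $c$ and classes $z_m\in H^1(\mathbb Z[\mu_m,1/mpND_K],\mathbf M)$, for squarefree $m$ prime to $cpND_K$, with the following properties.*

1. *$z_1=t\mathcal Z$ for a generator $t$ of $I_{\rm ac}$.*
2. *At each place above $p$, the image of $z_m$ in the cohomology of $\mathbf M/\mathbf M^+$ is zero.*
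3. *The corestriction of $z_m$ to $\mathbb Q$ is $(\prod_{\ell\mid m}q_\ell)z_1$, where $q_\ell\in A$ is congruent modulo $\ell-1$ to a unit times $\det(1-\operatorname{Fr}_\ell\mid\mathbf M)$.*

*Proof.* The class $\mathcal Z$ is obtained from the Beilinson–Flach class ${}_c\mathcal{BF}_1$ of [KLZ17, §8.1] by specialization and division by a unit. Apply the same specialization to ${}_c\mathcal{BF}_m$.

The resulting classes have coefficients in the lattice given by the open modular curve, which may be larger than $\mathbf M$. Multiplication by a generator of $I_{\rm ac}$ maps that lattice into $\mathbf M$ and respects the filtrations [Xu26a, §2.4]. Let $z_m$ be the image under this map. Then (1) holds.

Part (2) is [KLZ17, Proposition 8.1.7]. Part (3) is the norm relation [LLZ14, Theorem 3.4.1], whose polynomial agrees with the Euler factor modulo $\ell-1$ up to a unit. For families, see the proof of [KLZ17, Theorem 11.4.1]. This relation holds in the cohomology of a product of modular curves and needs no residual hypothesis. ∎

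### 3.2. A general point of a divisor

Let $\mathfrak q$ be a height-two prime of $A$. The normalization $\mathfrak o$ of $A/\mathfrak q$ is the ring of integers of a local field $\mathscr K$, possibly of characteristic $p$. Let $\pi$ be a uniformizer, and let $\xi:G_K\to1+\pi\mathfrak o$ be the specialization of $\Psi^{-1}$. Put
$$M=\mathbf M\otimes\mathfrak o,\qquad W=M\otimes\mathscr K=\operatorname{Ind}(T\otimes\xi),\qquad W^\dagger=W^*(1)=\operatorname{Ind}(T\otimes\xi^{-1}).$$
Let $H\subset G_S$ be the normal subgroup which fixes $K_\infty$ and acts trivially on $T$.

**Lemma 3.2.** *Every height-one prime $\mathfrak P\ne I_{\rm ac}$ is contained in a height-two prime $\mathfrak q\not\supset I_{\rm ac}$ with the following properties.*

1. *$W$ is absolutely irreducible, and restriction to $H$ is injective on $H^1(G_S,W)$ and on $H^1(G_S,W^\dagger)$.*
2. *The space $\mathcal X=H^1(C\otimes\mathscr K)$ is the subspace of $H^1(G_S,W)$ defined by the local conditions $\operatorname{im}H^1(U_v\otimes\mathscr K)$. Let $\mathcal Y\subset H^1(G_S,W^\dagger)$ be defined by the orthogonal conditions. Then (2.1) identifies $H^2(C\otimes\mathscr K)$ with $\mathcal Y^*$.*
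3. *Either $W^\dagger\not\simeq W$, or an alternating pairing identifies $W^\dagger$ with $W$ and $\mathcal Y$ with a subspace of $\mathcal X$.*

*Proof.* Infinitely many height-two primes contain $\mathfrak P$, and an element outside $\mathfrak P$ lies in only finitely many of them. We may therefore discard finitely many at each step. In particular we arrange that $\xi(\gamma_-)\ne1$, that $\operatorname{char}\mathscr K=0$ unless $\mathfrak P=(\varpi)$, and that $\xi(\gamma_+)\ne1$ unless $\mathfrak P=I_{\rm cyc}$.

(1) The two summands of $W|_{G_K}$ are absolutely irreducible by Lemma 2.1. The element $g_0$ acts on them by the distinct scalars $\xi(\gamma_-)^{\pm1}$, so $W$ is absolutely irreducible. Moreover $g_0$ is central in the image of $G_K$ in $G_S/H$, and acts on $T\otimes\xi^{\pm1}$ by a scalar different from $1$. By Shapiro's lemma, $H^1(G_S/H,W)$ and $H^1(G_S/H,W^\dagger)$ therefore vanish.

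(2) The decomposition groups above $p$ are open in $\Gamma_K$. So for all but finitely many $\mathfrak q$,
$$H^0(\mathbb Q_p,W/W^+)=H^2(\mathbb Q_p,W^+)=0.$$
Let $v\in S\setminus\{p\}$. In characteristic zero, $U_v\otimes\mathscr K$ is the unramified complex of $W$. In characteristic $p$ we arrange that $\xi(\operatorname{Fr}_w)\ne1$ for $w\mid v$. This principal unit is then transcendental over $\mathbb F_p$, so $U_v\otimes\mathscr K$ and $C(\mathbb Q_v,W)$ are both acyclic.

Thus, for all $v\in S$, we have $H^0(U_v\otimes\mathscr K)=H^0(\mathbb Q_v,W)$ and $H^2(U_v\otimes\mathscr K)=0$. The claim follows from the definition of $C$ and Poitou–Tate duality.

(3) Suppose $W^\dagger\simeq W$. Comparing the determinants of the summands over $K$ shows that $\xi^{-1}$ equals $\xi$ or its conjugate. The first case forces $\xi=1$, which is excluded. So $\xi$ is anticyclotomic, $\mathfrak P=I_{\rm cyc}$, and $\operatorname{char}\mathscr K=0$.

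Now $\operatorname{Ind}\xi$ is orthogonal, so $W=T\otimes\operatorname{Ind}\xi$ is symplectic. The hyperplane $W^+$ contains its orthogonal complement, and the unramified conditions are self-dual. Hence $\mathcal Y\subset\mathcal X$. ∎

Fix such a $\mathfrak q$ and put $h=\dim\mathcal Y$. By Lemma 2.2(1), $\dim\mathcal X=h+1$.

### 3.3. Bilinear forms attached to Galois elements

Choose cocycles representing bases $x_0,\dots,x_h$ of $\mathcal X$ and $y_1,\dots,y_h$ of $\mathcal Y$. In the self-dual case take $y_j=x_j$. We represent all other classes by linear combinations of these cocycles.

For $x\in\mathcal X$ and $y\in\mathcal Y$, all local invariants of $x\cup y\in H^2(G_S,\mathscr K(1))$ vanish. Since $\mathbb Z[1/S]$ has trivial class group, $x\cup y=0$. Choose continuous cochains $e=e_{x,y}$, bilinearly in $(x,y)$, with $de=x\cup y$. Explicitly,
$$e(gg')=e(g)+g\,e(g')-\langle x(g),g\,y(g')\rangle. \tag{3.1}$$

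Fix a basis of $\mathbb Z_p(1)$. Let $\mathcal U$ be the set of $g\in G_S$ which fix $E$ and have no eigenvalue $1$ on $W$. It contains $g_0$. For $g\in\mathcal U$, define
$$\beta_g(x,y)=e(g)-\langle(g-1)^{-1}x(g),\,y(g)\rangle.$$
We regard $\beta_g$ as a linear map $\mathcal X\to\mathcal Y^*$.

**Proposition 3.3.** *Suppose $h>0$. There are $g_1,\dots,g_d\in\mathcal U$ such that the maximal minors of $\sum_iu_i\beta_{g_i}$ have greatest common divisor $1$ in $\mathscr K[u_1,\dots,u_d]$.*

*Proof.* Let $\mathcal B$ be the span of all the $\beta_g$.

*Step 1: commutators.* Let $\sigma,\tau\in H$ and $s=\sigma\tau\sigma^{-1}\tau^{-1}$. The group $H$ fixes $\mu_{p^\infty}$, and $E/\mathbb Q(\mu_{p^\infty})$ is abelian. So $s$ fixes $E$, and $sg_0\in\mathcal U$. The cocycles $x$ and $y$ are homomorphisms on $H$, so they vanish at $s$. By (3.1),
$$\beta_{sg_0}(x,y)-\beta_{g_0}(x,y)=e(s)=\langle x(\tau),y(\sigma)\rangle-\langle x(\sigma),y(\tau)\rangle. \tag{3.2}$$

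*Step 2: the space $\mathcal B$.* Suppose first that $W^\dagger\not\simeq W$. The vectors $\bigl((x_i(\sigma))_i,(y_j(\sigma))_j\bigr)$, for $\sigma\in H$, span a $G_S$-stable subspace of $W^{h+1}\oplus(W^\dagger)^h$. If it were proper, Schur's lemma would give a nontrivial combination of the $x_i$, or of the $y_j$, vanishing on $H$. Lemma 3.2(1) excludes this.

The right side of (3.2) is bilinear in the vectors attached to $\sigma$ and $\tau$. We may therefore replace them by arbitrary vectors and still obtain an element of $\mathcal B$. Vectors with a single nonzero component give the elementary matrices. So $\mathcal B$ contains every bilinear form on $\mathcal X\times\mathcal Y$.

In the self-dual case, the vectors $(x_i(\sigma))_i$ span $W^{h+1}$ for the same reason. As the pairing is alternating, (3.2) gives the matrices
$$\bigl(\langle w_i,w'_j\rangle+\langle w_j,w'_i\rangle\bigr)_{i,j},\qquad w,w'\in W^{h+1}.$$
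So $\mathcal B$ contains the restriction to $\mathcal X\times\mathcal Y$ of every symmetric form on $\mathcal X$. The same statement holds in the first case, for any embedding of $\mathcal Y$ as a hyperplane of $\mathcal X$.

*Step 3: a pencil.* Choose a basis of $\mathcal X$ with no vector in $\mathcal Y$. In this basis, let $\beta'$ be the identity form and $\beta''$ a diagonal form with distinct entries. Over $\overline{\mathscr K}$, the radical of a nonzero member of their pencil is zero or a coordinate line. It therefore meets $\mathcal Y$ trivially, and the induced map $\mathcal X\to\mathcal Y^*$ is surjective.

Choose the $g_i$ so that the $\beta_{g_i}$ form a basis of $\mathcal B$. A common factor of positive degree of the minors would be homogeneous. It would vanish at some point of the projective line spanned by $\beta'$ and $\beta''$, contradicting surjectivity. ∎

### 3.4. Patching

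Let $z\in\ker B\subset A^{a+1}$ represent $z_1$. Put $R=A[[u_1,\dots,u_d]]$.

**Proposition 3.4.** *Let $g_1,\dots,g_d\in\mathcal U$ and $P=\bigoplus_i(g_i-1\mid\mathbf M)$. There are a matrix $B_\infty$ and a vector $z_\infty$ over $R$, with $B_\infty z_\infty=0$, having the following properties.*

1. *For some $q\in A^\times\det P$,*
$$B_\infty(0)=\begin{pmatrix}B&*\\0&P\end{pmatrix},\qquad z_\infty(0)=\begin{pmatrix}qz\\0\end{pmatrix}.$$
*In particular, over $\mathscr K$, the kernel and cokernel of $B_\infty(0)$ are $\mathcal X$ and $\mathcal Y^*$.*
2. *The map $\mathcal X\to\mathcal Y^*$ induced by $\frac{\partial B_\infty}{\partial u_i}(0)$ is $\epsilon_i\beta_{g_i}$, with $\epsilon_i\in\mathscr K^\times$.*

*Proof. Step 1: finite level.* By Chebotarev's theorem, for each $n$ we can choose distinct primes $\ell_{1,n},\dots,\ell_{d,n}$, prime to $cpND_K$, such that:

- each $\ell_{i,n}$ splits completely in $\mathbb Q(\mu_{p^n},v^{1/p^n}:v\in S)$;
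- suitable Frobenius elements $\operatorname{Fr}_{i,n}\in G_S$ tend to $g_i$ as $n\to\infty$.

Let $Q_n$ be the set of these primes. Let $\chi_{i,n}:G_{\mathbb Q}\to\mathbb Z/p^n$ cut out the subfield of degree $p^n$ of $\mathbb Q(\mu_{\ell_{i,n}})$. Each $v\in S$ is a $p^n$-th power modulo $\ell_{i,n}$, so $\chi_{i,n}$ vanishes on $G_{\mathbb Q_v}$.

Put $R_n=R/((1+u_i)^{p^n}-1)_i$. Let $\mathbf M_n$ be $\mathbf M\otimes R_n$ twisted by $\prod_i(1+u_i)^{\chi_{i,n}}$. Let $C_n$ be its Selmer complex for $G_{S\cup Q_n}$, with conditions $U_v\otimes R_n$ at $S$ and no condition at $Q_n$. There is a localization triangle
$$C\to C_n\otimes_{R_n}^{\mathbf L}A\to\bigoplus_i\bigl[\mathbf M\xrightarrow{\ \ell_{i,n}^{-1}\operatorname{Fr}_{i,n}-1\ }\mathbf M\bigr],$$
with the last complex in degrees $1$ and $2$. Write $P_n$ for its differential. Then $C_n\otimes^{\mathbf L}A$ is represented by a matrix
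$$\begin{pmatrix}B&J_n\\0&P_n\end{pmatrix}.$$
This two-term complex is the sum of a minimal complex and identity maps. It therefore lifts to a matrix $B_n$ over $R_n$ representing $C_n$.

Let $m=\prod_i\ell_{i,n}$. Corestrict $z_m$ to the field cut out by the $\chi_{i,n}$ and apply Shapiro's lemma. By Proposition 3.1(2) and the proof of Lemma 2.2(2), we obtain $z^{(n)}\in H^1(C_n)=\ker B_n$. By Proposition 3.1(3), its value at $u=0$ is $\bigl((\prod_iq_{\ell_{i,n}})z,\,0\bigr)$.

*Step 2: the limit.* Lift the entries of $B_n$ and $z^{(n)}$ to the compact ring $R$, and pass to a convergent subsequence. The ideals $\ker(R\to R_n)$ tend to zero, so the limits satisfy $B_\infty z_\infty=0$. Since $\ell_{i,n}\to1$ in $\mathbb Z_p$ and $\operatorname{Fr}_{i,n}\to g_i$, assertion (1) follows.

*Step 3: the derivative as a cup product.* Fix $i$, $x\in\mathcal X$ and $y\in\mathcal Y$. Let $\phi:\mathscr K^a\to\mathscr K$ be the functional on $\operatorname{coker}(B\otimes\mathscr K)$ given by $y$. For large $n$, the functional
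$$\phi_n=(\phi,\,-\phi J_nP_n^{-1})$$
kills the image of $B_n(0)$. Its limit is the functional defined by $y$ on the cokernel of $B_\infty(0)$. We must therefore compute
$$\lim_n\ \phi_n\Bigl(\tfrac{\partial B_n}{\partial u_i}(0)\,(x,0)\Bigr). \tag{3.3}$$

For $\ell=\ell_{j,n}$, put $w_\ell=(\operatorname{Fr}_{j,n}-1)^{-1}x(\operatorname{Fr}_{j,n})$. Then $x=dw_\ell$ on $G_{\mathbb Q_\ell}$. The inverses occurring in $w_\ell$ and $\phi_n$ stay bounded as $n\to\infty$. After scaling $x$ and $y$, we may thus assume that $x,y,e,w_\ell,\phi_n$ are integral for all large $n$, and that $x$ comes from $H^1(C\otimes\mathfrak o)$.

Put $\mathfrak o_n=\mathfrak o/\pi^n$, $M_n=M/\pi^n$ and $\chi=\chi_{i,n}$. Base change $C_n$ to the dual numbers $\mathfrak o_n[\varepsilon]$, by $u_i\mapsto\varepsilon$ and $u_j\mapsto0$ for $j\ne i$. The global differential becomes $d+\varepsilon\chi\cup(-)$, and the local complexes at $S$ are undeformed. Computing the connecting homomorphism in both models shows that $\frac{\partial B_n}{\partial u_i}(0)(x,0)$ represents
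$$\pm(\chi\cup x,0,0)\in H^2(C_n\otimes\mathfrak o_n).$$

Trivialize $\chi\cup x$ locally, by $0$ at $v\in S$ and by $-\chi\cup w_\ell$ at $\ell\in Q_n$. This defines a class $b\in H^2_c(G_{S\cup Q_n},M_n)$. It maps to $(\chi\cup x,0,0)$ under
$$H^2_c(G_{S\cup Q_n},M_n)\to H^2_c(G_S,M_n)\to H^2(C\otimes\mathfrak o_n)\to H^2(C_n\otimes\mathfrak o_n).$$
We have $H^2_c(G_S,M_n)=H^2_c(G_S,M)/\pi^n$, because $H^3_c(G_S,M)=0$. So $\phi_n$ pulls back to the Poitou–Tate pairing with $y$ on this group. Hence the $n$-th term of (3.3) is congruent to $\pm\langle b,y\rangle$ modulo $\pi^n$.

*Step 4: evaluation.* Since $\chi\cup x\cup y=-d(\chi\cup e)$ and $\chi$ vanishes at $S$,
$$\langle b,y\rangle=\pm\sum_{\ell\in Q_n}\operatorname{inv}_\ell\bigl(\chi\cup(e-w_\ell\cup y)\bigr).$$
Each $e-w_\ell\cup y$ is an unramified cocycle. For $\ell\ne\ell_{i,n}$ the character $\chi$ is also unramified, and the term vanishes.

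At $\ell=\ell_{i,n}$ the character $\chi$ is totally ramified. Cup product with it is then an isomorphism $H^1_{\rm ur}(\mathbb Q_\ell,\mu_{p^n})\to\mathbb Z/p^n$. So the sum equals
$$\epsilon_{i,n}\bigl(e(\operatorname{Fr}_{i,n})-\langle w_\ell,y(\operatorname{Fr}_{i,n})\rangle\bigr),$$
where $\epsilon_{i,n}\in\mathbb Z_p^\times$ does not depend on $x$ or $y$. The expression in parentheses tends to $\beta_{g_i}(x,y)$. Passing to a subsequence on which the $\epsilon_{i,n}$ converge proves (2). ∎

## 4. The Euler system divisibility

For a matrix $B'$ with one more column than rows, let $\Delta(B')\in\ker B'$ be its vector of signed maximal minors. Over a unique factorization domain, if $\Delta(B')\ne0$, then $\ker B'$ is generated by $\Delta(B')$ divided by the greatest common divisor of its entries.

Comparing local conditions at $\mathfrak p$, and using (2.2), gives an exact sequence
$$0\to H^1(C)\to H^1(K_{\mathfrak p},\operatorname{Fil}^-\mathbf T)\to H^2(C_{\rm ord,ord})\to H^2(C)\to H^2(K_{\mathfrak p},\operatorname{Fil}^-\mathbf T). \tag{4.1}$$
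The last term is pseudo-null. By (2.2) again, $H^2(C)=\operatorname{coker}B$ vanishes after localization at $I_{\rm ac}$. In particular $\Delta(B)\ne0$.

**Theorem 4.1.** *We have $\mathcal Z=\delta\cdot\Delta(B)$ for some $\delta=\delta(f/K)\in A$.*

*Proof.* Such a $\delta$ exists in $\operatorname{Frac}A$. Since $A$ is normal, it suffices to show that $\delta\in A_{\mathfrak P}$ for every height-one prime $\mathfrak P$. This is clear when $B$ is surjective over $A_{\mathfrak P}$, and so for $\mathfrak P=I_{\rm ac}$.

For any other $\mathfrak P$, choose $\mathfrak q$ as in Lemma 3.2. If $h=0$, then $B$ is surjective over $A_{\mathfrak q}$ and we are done. Otherwise choose the $g_i$ as in Proposition 3.3, and let $B_\infty$ and $z_\infty$ be given by Proposition 3.4.

Let $R'$ be the localization of $R$ at the prime $(\mathfrak q,u_1,\dots,u_d)$. It is a regular local ring with $R'/(u)=A_{\mathfrak q}$, and there is a local homomorphism $R'\to\mathscr K[[u]]$. Over $\mathscr K[[u]]$, row and column operations turn $B_\infty$ into the direct sum of an identity matrix and an $h\times(h+1)$ matrix
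$$\sum_i\epsilon_iu_i\beta_{g_i}+(\text{terms of degree}\ge2).$$

Suppose that a nonunit of $R'$ divides all maximal minors of $B_\infty$. Its image in $\mathscr K[[u]]$ is nonzero and has no constant term. The leading form of this image divides all maximal minors of $\sum_i\epsilon_iu_i\beta_{g_i}$, contrary to Proposition 3.3.

Hence $\Delta(B_\infty)$ generates the kernel of $B_\infty$ over $R'$, and $z_\infty\in R'\Delta(B_\infty)$. Setting $u=0$ gives
$$qt\,\mathcal Z\in A_{\mathfrak q}\cdot\det P\cdot\Delta(B).$$
The elements $q$, $t$ and $\det P$ are units of $A_{\mathfrak q}$. So $\delta\in A_{\mathfrak q}\subset A_{\mathfrak P}$. ∎

*Proof of Theorem C.* The characteristic ideal of $H^2(C)$ is generated by the greatest common divisor of the maximal minors of $B$. Theorem 4.1 therefore gives
$$\operatorname{char}\bigl(H^1(C)/A\mathcal Z\bigr)=\delta\cdot\operatorname{char}H^2(C).$$
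Divide the first two terms of (4.1) by $A\mathcal Z$. By Theorem 2.3(1), the second quotient has characteristic ideal $(\mathcal L_p^{\rm PR}(f/K))$. Multiplicativity of characteristic ideals yields
$$(\mathcal L_p^{\rm PR}(f/K))=\bigl(\delta(f/K)\,\Theta_{\rm ord}(f/K)\bigr). \tag{4.2}$$
Since $\Theta_{\rm ord}(f/K)$ generates $\operatorname{char}X_{\rm ord}(f/K_\infty)$, the theorem follows. ∎

## 5. Applications to Iwasawa main conjectures

From now on we assume (irr). This hypothesis is preserved by quadratic twists.

### 5.1. The two-variable main conjectures

*Proof of Theorem A.* By (4.2) and Theorem 2.3(3), it suffices to show that $\delta(f/K)$ is a unit.

*Step 1: $K$ satisfies* (Heeg). Choose a prime $\ell_0\equiv1\pmod 8$, not dividing $pND_K$, such that $F=\mathbb Q(\sqrt{\ell_0})$ satisfies the first two conditions of Theorem 2.3(4). These are congruence conditions on $\ell_0$ modulo $8$, $D_K$, $p$ and the odd primes dividing $N$. The moduli are pairwise coprime, so $\ell_0$ exists.

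Each quadratic subfield of $FK$ ramifies at a prime not dividing $Np$. So $FK$ is linearly disjoint from the field cut out by $\overline T$ and $\mu_p$, and the third condition follows from (irr).

The pair $(f^F,K)$ also satisfies (spl). Hence $\delta(f/K)$ and $\delta(f^F/K)$ both lie in $A$. By Theorem 2.3(4) and (4.2), their product is a unit, so each is a unit.

*Step 2: general $K$.* For a quadratic twist $g$ of $f$ of level prime to $p$, put
$$d(g)=\mathcal L_p(g)/\Theta(g)\in\operatorname{Frac}(\Lambda)^\times/\Lambda^\times.$$
Let a bar denote reduction modulo $I_{\rm ac}$. Whenever $(g,K')$ satisfies (spl), formulas (2.2) and (4.2) and Theorem 2.3(2) give
$$\bar\delta(g/K')=d(g)\,d(g^{K'}).$$

Choose an imaginary quadratic field $K_0$, of odd discriminant different from $-3$, in which all primes dividing $pND_K$ split. Step 1 applies to $(f,K_0)$ and to $(f^K,K_0)$. The pair $(f^{K_0},K)$ satisfies (spl). Up to units,
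$$\bar\delta(f/K)\,\bar\delta(f^{K_0}/K)=d(f)\,d(f^K)\,d(f^{K_0})\,d(f^{KK_0})=\bar\delta(f/K_0)\,\bar\delta(f^K/K_0)=1.$$
Both factors on the left lie in $\Lambda$ by Theorem 4.1. So $\bar\delta(f/K)$ is a unit. Since $A$ is local, $\delta(f/K)$ is a unit. ∎

Determinants commute with base change, so we obtain a main conjecture along every $\mathbb Z_p$-extension of $K$.

**Corollary 5.1.** *Assume* (irr) *and* (spl). *Let $\Lambda'$ be the Iwasawa algebra of any $\mathbb Z_p$-extension of $K$. Then $H^2(C_{\rm ord,ord}\otimes^{\mathbf L}\Lambda')$ is torsion if and only if the image of $\mathcal L_p^{\rm PR}(f/K)$ in $\Lambda'$ is nonzero. In that case the image generates its characteristic ideal.*

### 5.2. The anticyclotomic main conjectures

Assume (Heeg), and put $\mathbf T_{\rm ac}=\mathbf T\otimes\Lambda_{\rm ac}$.

**Lemma 5.2.** *Let $w\mid p$. After localization at any height-one prime of $\Lambda_{\rm ac}$, the cohomology of $G_{K_w}$ with coefficients in $\operatorname{Fil}^\pm\mathbf T_{\rm ac}$ is concentrated in degree one and is free of rank one.*

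*Proof.* It suffices to show that, over the residue field of the prime, these two characters are neither trivial nor cyclotomic. At $(\varpi)$ they have infinite image, which proves the claim there.

For the other primes, write $w^m=(\lambda)$ with $m>0$. The element $\lambda/\bar\lambda\in K_w^\times$ has trivial image in $\operatorname{Gal}(K_\infty^{\rm ac}/K)$. On this element, the two characters and their Tate twists take values $\alpha^{\pm m}\bar\lambda^{2j}$, where $j\in\mathbb Z$ and $\alpha$ is the unit root of the Hecke polynomial at $p$. These algebraic numbers have complex absolute value $p^{m(j\pm(k-1)/2)}$. As $k$ is even, none of them equals $1$. ∎

By (2.1) and the lemma, the modules $X_{\rm ord}$ and $X_{\rm Gr}$ over $K_\infty^{\rm ac}$ have finite index in the second cohomology of the corresponding complexes over $\Lambda_{\rm ac}$.

We need the following consequence of the explicit reciprocity law of Castella and Hsieh. The primes above $p$ are labelled as in [Xu26a].

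**Theorem 5.3** ([CH18, §5, Theorem 5.7]). *Suppose $p\nmid(k-1)!\,\varphi(N)$. Heegner cycles give a class $\kappa\in\mathcal S$ such that, in $\Lambda_{\rm ac}^{\rm ur}[1/p]$,*
$$\operatorname{char}\bigl(H^1(K_{\bar{\mathfrak p}},\operatorname{Fil}^+\mathbf T_{\rm ac})/\Lambda_{\rm ac}\operatorname{loc}_{\bar{\mathfrak p}}\kappa\bigr)^2=(\mathcal L_p^{\rm BDP}(f/K)).$$

The passage from (1) to (2) below follows the argument of Castella and Wan in weight two.

*Proof of Theorem B.* (1) By Theorem A(2), the elements $\Theta_{\rm Gr}(f/K)$ and $\mathcal L_p^{\rm Gr}(f/K)$ generate the same ideal. Reduce modulo $I_{\rm cyc}$ and apply Theorem 2.3(3).

(2) Localize $\Lambda_{\rm ac}$ at a height-one prime $\mathfrak P$, and take all complexes over this discrete valuation ring. By (1) we have $H^1(C_{\rm rel,str})=0$. Lemma 5.2 gives exact sequences
$$0\to H^1(C_{\rm rel,ord})\to H^1(K_{\bar{\mathfrak p}},\operatorname{Fil}^+\mathbf T_{\rm ac})\to X_{\rm Gr}\to H^2(C_{\rm rel,ord})\to0,$$
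$$0\to\mathcal S\to H^1(C_{\rm rel,ord})\to H^1(K_{\mathfrak p},\operatorname{Fil}^-\mathbf T_{\rm ac})\xrightarrow{\ \partial\ }X_{\rm ord}\to H^2(C_{\rm rel,ord})\to0.$$
The first shows that $H^1(C_{\rm rel,ord})$ has rank one and that $H^2(C_{\rm rel,ord})$ is torsion. We have $\kappa\ne0$ by Theorem 5.3, and the third term of the second sequence is torsion-free. Hence $\mathcal S=H^1(C_{\rm rel,ord})$, the map $\partial$ is injective, and $X_{\rm ord}$ has rank one.

Let $\nu$ be the length of the cokernel of $\operatorname{loc}_{\bar{\mathfrak p}}:\mathcal S\to H^1(K_{\bar{\mathfrak p}},\operatorname{Fil}^+\mathbf T_{\rm ac})$. The Tate dual of $\mathbf T_{\rm ac}$ is its complex conjugate. So global duality, followed by conjugation, identifies the linear dual of $\partial$ with this localization map. Thus the cokernel of $\partial$ in $X_{\rm ord}/X_{\rm ord,tors}$ also has length $\nu$. The two sequences now give
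$$\operatorname{length}X_{\rm Gr}=2\nu+\operatorname{length}X_{\rm ord,tors}. \tag{5.1}$$

If $\mathfrak P\ne(\varpi)$, then by (1) and Theorem 5.3 the left side equals $2\nu+2\operatorname{length}(\mathcal S/\Lambda_{\rm ac}\kappa)$. This is the required equality at $\mathfrak P$.

If $\mathfrak P=(\varpi)$, the left side of (5.1) is zero by (1) and Theorem 2.3(3). So $X_{\rm ord,tors}$ vanishes at $\mathfrak P$. The module $\mathcal S$ is reflexive by Lemma 2.2(1), hence free of rank one over $\Lambda_{\rm ac}$. By the normalization of $\kappa$, the quotient $\mathcal S/\Lambda_{\rm ac}\kappa$ also vanishes at $\mathfrak P$.

(3) Let $\mathfrak P$ be the augmentation ideal. Since $p\nmid N$, the specialization of $C_{\rm ord,ord}$ at $\mathfrak P$ has first cohomology $H^1_f(K,V)$. Its second cohomology has the same dimension, namely one. So $X_{\rm ord}$ is cyclic of rank one at $\mathfrak P$, and hence free there. By (2), $\kappa$ generates $\mathcal S_{\mathfrak P}$. Since $\mathcal S_{\mathfrak P}/\mathfrak P\mathcal S_{\mathfrak P}$ injects into $H^1_f(K,V)$, the specialization of $\kappa$ is nonzero. ∎
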